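# Selling to Subadditive Buyers Truthfully: A Constant Fraction of the Optimal Revenue via Randomized Contracts

Claude

*Autonomous unpublished manuscript*

We study a seller who offers $m$ items to $n$ buyers whose valuations are *subadditive over independent items*. The benchmark is the largest revenue of a randomized, Bayesian incentive compatible mechanism. A central question in multi-item mechanism design is whether a mechanism that is truthful in *dominant strategies* can always earn a constant fraction of this benchmark, and whether it can be found efficiently.

To our knowledge, the best previous guarantee in dominant strategies loses a factor $O(\log\log m)$. A constant factor was known only at the equilibria of non-truthful auctions, and polynomial-time constant-factor algorithms covered only narrower classes of valuations. We answer both parts of the question positively. Using value and demand queries, we compute in polynomial time a sequential mechanism that posts bundle prices and earns at least $1/1548$ of the optimal revenue. One step parallels an idea from contract design: once an agent is assigned a *lottery* over payment vectors, the designer's problem becomes a linear program that the ellipsoid method can handle. We build such a program for the seller, resolve the conflicts among the buyers' demands with a branching process, and turn the result into prices.

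## 1 Introduction

A seller with several items and several buyers rarely has an optimal mechanism that is practical to compute or to run. Research has therefore focused on mechanisms in which buyers face transparent choices and the seller loses only a constant factor of revenue.

The standard general model for this question has valuations that are *subadditive over independent items* (Rubinstein and Weinberg, 2015). A buyer holds independent private information about each item, and never values a union of bundles more than the sum of their values. For example, a firm may have a private estimate for each of several advertising channels whose audiences overlap. The model includes additive, unit-demand, submodular and XOS valuations over independent items.

For many buyers with XOS valuations, Cai and Zhao (2017) obtain a constant factor with sequential posted prices. For subadditive valuations their factor is $O(\log m)$, which Dütting, Kesselheim and Lucier (2020) improve to $O(\log\log m)$. Cai, Chen and Wu (2023) reach a constant, but their auctions are not truthful, and the guarantee requires the buyers to play a Bayes–Nash equilibrium. This leaves two questions. Is a constant factor possible in dominant strategies? Can such a mechanism be computed in polynomial time, although each buyer has exponentially many types?

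### 1.1 Original Contributions

We answer both questions positively (Theorem 3). Our mechanism visits the buyers in order and posts a price for each bundle of unsold items. It is computed in polynomial time, and each price can be evaluated in polynomial time. It earns a constant fraction of the optimal Bayesian revenue. In particular, deterministic dominant-strategy mechanisms are within a constant factor of randomized Bayesian ones for the whole subadditive class.

Our linear program in Section 4 parallels, and takes its terminology from, that of Castiglioni, Marchesi and Gatti (2022) for principal-agent problems. They replace the payment vector offered to an agent with a distribution over payment vectors. The design problem then becomes a linear program with many columns and few rows, and its dual is separated through the agent's best-response problem. In their program the rows are incentive constraints. In ours they are supply constraints, and the best-response problem is a demand query.

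After the preliminaries in Section 2, we give in Section 3 an upper bound on the optimal revenue. Its thresholds come from a small transportation problem and do not depend on the optimal mechanism. Selling single items covers all the terms of the bound but one.

In Section 4, we cover the remaining term with *randomized contracts*. A contract consists of item prices and a target level of value. We compute lotteries over contracts under which no item is over-demanded in expectation.

In Section 5, we resolve the conflicts among realized demands. We use the random scores of Correa and Cristi (2023), who obtain them from a fixed-point theorem. For our contracts, the required fixed point is the height of a subcritical branching process, so it can be sampled efficiently.

Finally, in Section 6, we price each bundle at a flat fee plus the loss that its sale causes to later fees. This gives the main result.

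Two features of the result should be kept in mind. First, the prices are bundle prices, and we do not obtain a constant factor with item prices. Second, we do not claim that a buyer can find their *best* bundle in polynomial time. The revenue guarantee does not require this: it holds as long as each buyer purchases something whenever one efficiently computable bundle is profitable. We have not optimized the constant.

### 1.2 Related Works

**Works on Revenue Maximization.** Constant factors are known for unit-demand buyers (Chawla et al., 2010), additive buyers (Babaioff et al., 2014; Yao, 2015; Cai, Devanur and Weinberg, 2016), matroid-constrained buyers (Chawla and Miller, 2016), and a single subadditive buyer (Rubinstein and Weinberg, 2015). The closest works to ours are the three cited above and that of Cai, Oikonomou and Zhao (2022). The latter compute constant-factor mechanisms in polynomial time for constrained-additive buyers, and for XOS buyers given an oracle stronger than the demand oracle. Our upper bound follows the core–tail approach of this literature. In particular, the use of two families of thresholds, of rationed item prices, and of concentration to justify fees follows Cai and Zhao (2017). For a single unit-demand buyer, Kothari et al. (2019) give a quasi-polynomial approximation scheme, and Jin and Lu (2026) study the ratio of a simple mechanism. Exact optimization is #P-hard already for one additive buyer with i.i.d. values (Liu, Liu and Wang, 2026).

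**Works on Subadditive Prophet Inequalities.** Correa and Cristi (2023) prove that an online algorithm can obtain a constant fraction of the optimal *welfare*. We borrow their scores, their comparison with an independently sampled threshold, and their symmetry argument, which is related to that of Feldman et al. (2013). Building a fixed point on a random tree is a standard method in probability (Aldous and Bandyopadhyay, 2005). Pricing by opportunity cost is also classical, and Banihashem et al. (2024) show that every prophet inequality has a posted-price implementation that preserves welfare. Our prices are instead designed to collect revenue. Guarantees for buyers who do at least as well as a suggested action are studied by Cai, Thomas and Weinberg (2020).

**Works on Randomized Menus.** Castiglioni, Marchesi and Gatti (2022) prove that menus of deterministic contracts are inapproximable, while almost-optimal menus of randomized contracts can be computed efficiently. Briest et al. (2015) had found a similar contrast between item prices and lotteries. Both algorithms need an explicit list of types, which is unavailable here. The use of the ellipsoid method with approximate separation follows Carr and Vempala (2002).

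## 2 Preliminaries

Section 2.1 defines the seller's problem, and Section 2.2 describes the mechanisms that we design.

### 2.1 The Seller's Problem

There are $n$ buyers and a set $M$ of $m$ items. For $y\in\mathbb R^M$ and $S\subseteq M$, we write $y(S):=\sum_{j\in S}y_j$. Buyer $i$ has a private type $t_i=(t_{ij})_{j\in M}$ and values a bundle $S$ at $v_i(t_i,S)$. Utilities are quasi-linear.

**Assumption 1.** *The $nm$ variables $t_{ij}$ are independent and have finite supports. Each $v_i(t_i,\cdot)$ is monotone and subadditive, with $v_i(t_i,\varnothing)=0$. The value $v_i(t_i,S)$ depends only on $(t_{ij})_{j\in S}$.*

Let $V_{ij}:=v_i(t_i,\{j\})$, which is a function of $t_{ij}$. The input lists the support of every $t_{ij}$, with rational probabilities and the values $V_{ij}$. We denote its size by $I$.

Valuations are accessed through two oracles. A *value query* returns $v_i(t_i,S)$, a rational of polynomial length. A *demand query* receives item prices and returns a bundle maximizing value minus price, under a fixed tie-breaking rule. An item priced above $V_{ij}$ is never demanded, so we may use infinite prices. Oracle calls and coin flips with rational bias count as single steps.

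Any mechanism gives type $t_i$ a random bundle $\sigma_i(t_i)$ and an expected payment $p_i(t_i)$, where the randomness includes the other buyers' types. The mechanism is *Bayesian incentive compatible* (BIC) and *interim individually rational* if, for all $i,t_i,t_i'$,

$$\mathbb E\,v_i(t_i,\sigma_i(t_i))-p_i(t_i)\ \ge\ \max\big\{0,\ \mathbb E\,v_i(t_i,\sigma_i(t_i'))-p_i(t_i')\big\}.$$

We denote by $\mathrm{OPT}$ the largest expected revenue of such a mechanism.

### 2.2 Sequential Menus

In a *sequential menu*, the seller first flips all their coins and then visits buyers $1,\dots,n$. The interaction with buyer $i$ has two steps:

1. The seller shows the set $S$ of unsold items and a price $P_i(T\mid S)\in[0,\infty]$ for every nonempty $T\subseteq S$.
2. The buyer purchases one bundle or leaves.

As usual, a buyer who is indifferent between purchasing and leaving purchases. Each buyer acts once and cannot influence their own prices. Hence, for every outcome of the coins, a sequential menu is *dominant-strategy incentive compatible* (DSIC) and ex-post individually rational.

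## 3 A Computable Upper Bound on the Optimal Revenue

We begin by separating the unusually high item values from the others. Consider the following LP, which has one variable $\varphi_{ij}(t_{ij})\in[0,1]$ for each support point:

$$\max\ \sum_{i,j}\mathbb E[V_{ij}\varphi_{ij}]\quad\text{s.t.}\quad \sum_j\mathbb E\varphi_{ij}\le\tfrac12\ \ \forall i,\qquad \sum_i\mathbb E\varphi_{ij}\le\tfrac12\ \ \forall j. \tag{1}$$

Fix an optimal solution, and let $c_i\ge0$ and $\beta_j\ge 0$ be optimal dual multipliers of the two families of constraints. All of these can be computed in polynomial time. Define

$$\zeta_{ij}:=\mathbb E\varphi_{ij},\qquad a_{ij}:=\beta_j+c_i,\qquad B:=\sum_j\beta_j,\qquad C:=\sum_ic_i .$$

Item $j$ is *large* for buyer $i$ if $V_{ij}>a_{ij}$, and *small* otherwise. Let $M_i(t_i)$ be the set of small items. Complementary slackness gives

$$\Pr[V_{ij}>a_{ij}]\le\zeta_{ij}\le\Pr[V_{ij}\ge a_{ij}],\qquad \sum_{i,j}a_{ij}\zeta_{ij}=\frac{B+C}2 .$$

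Next, let

$$r_{ij}:=\max_{x\ge a_{ij}}\ x\cdot\min\{\zeta_{ij},\Pr[V_{ij}\ge x]\},\qquad R:=\sum_{i,j}r_{ij}.$$

When $r_{ij}>0$, the maximum is attained at a support value. Taking $x=a_{ij}$ shows that $r_{ij}\ge a_{ij}\zeta_{ij}$, and therefore

$$B+C\le 2R. \tag{2}$$

Moreover,

$$x\cdot\Pr[V_{ij}\ge x\text{ and }j\text{ is large for }i]\le r_{ij}\qquad\forall x\ge0. \tag{3}$$

For $x\ge a_{ij}$ this follows from the definition of $r_{ij}$. For $x<a_{ij}$ the left side is at most $a_{ij}\zeta_{ij}$.

The quantity $R$ can be collected by selling at most one item to each buyer. Proofs that do not appear in the main text are in the Appendix.

**Lemma 1.** *A sequential menu with expected revenue at least $R/4$ can be computed in polynomial time. It offers only single items.*

The rest of the revenue is controlled by the buyers' surplus on small items. For $y\in\mathbb R_+^M$, define

$$u_i(t_i,y):=\max_{T\subseteq M_i(t_i)}\big\{v_i(t_i,T)-\beta(T)-y(T)\big\},$$

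$$\Lambda(y):=y(M)+\sum_i\mathbb E\,u_i(t_i,y),\qquad \Lambda^*:=\inf_{y\ge0}\Lambda(y).$$

One demand query and one value query compute $u_i(t_i,y)$. By subadditivity, $0\le u_i\le mc_i$, so $\Lambda^*\le\Lambda(0)\le mC$.

**Lemma 2.** $\mathrm{OPT}\le 3R+2B+2\Lambda^*$.

If $C=0$, then $\Lambda^*=0$ and Lemma 1 already gives a constant factor. We assume $C>0$ until the proof of Theorem 3.

## 4 Randomized Contracts: A Linear Program and Its Separation Oracle

In this section, we cover $\Lambda^*$ with lotteries over contracts. The contracts are not posted to the buyers. They describe an ideal behavior, from which Section 6 derives the posted prices.

**Definition 1.** A *contract* for a buyer $i$ with $c_i>0$ is a pair $\kappa=(y,w)$, with item prices $y\in\mathbb R_+^M$ and a *level* $w\in\{c_i,2c_i,\dots,mc_i\}$. Type $t_i$ *accepts* it if $u_i(t_i,y)\ge w$. The *request* $X_i$ of type $t_i$ is defined as follows.

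- If $t_i$ does not accept, then $X_i=\varnothing$.
- Otherwise, let $D$ be the bundle returned by the demand oracle at prices $\beta+y$ on small items and $\infty$ on large items. If $y(D)<w$, then $X_i=D$. If $y(D)\ge w$, then $X_i$ is the shortest prefix of $D$, in a fixed order of the items, with $y(X_i)\ge w$.

Every buyer also has a *null contract*, which has level $0$ and is never accepted. A *randomized contract* $\gamma^i$ is a finitely supported distribution over the contracts of buyer $i$.

We need two properties. First, a request is valuable enough and not too expensive.

**Lemma 3.** *If $t_i$ accepts $(y,w)$, then $v_i(t_i,X_i)\ge w$ and $y(X_i)\le2w$.*

Second, a single level captures the expected surplus. This is the concentration argument of Rubinstein and Weinberg (2015) and Cai and Zhao (2017).

**Lemma 4.** *If $\Pr[u_i(t_i,y)\le a]\ge1/4$, then $\mathbb E\,u_i(t_i,y)\le2a+4c_i$.*

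Let $s_i(\kappa)$ be the probability that buyer $i$ accepts $\kappa$, and let $q_{ij}(\kappa):=\Pr[j\in X_i]$. We want to maximize the total accepted level while requesting each item at most half a time in expectation. With one contract per buyer, this is a nonconvex problem. For instance, a buyer with a known type violates the supply bound under every contract that they accept. With randomized contracts, it is an LP:

$$\max_{\gamma\ge0}\ \sum_{i,\kappa}\gamma^i_\kappa\,w_\kappa s_i(\kappa)\quad\text{s.t.}\quad\sum_{i,\kappa}\gamma^i_\kappa\,q_{ij}(\kappa)\le\tfrac12\ \ \forall j,\qquad\sum_\kappa\gamma^i_\kappa\le1\ \ \forall i. \tag{4}$$

The unused probability goes to the null contract. The LP has infinitely many columns but only $n+m$ rows. Its dual is

$$\min_{z,\eta\ge0}\ \tfrac12z(M)+\sum_i\eta_i\quad\text{s.t.}\quad\eta_i+\sum_jz_jq_{ij}(\kappa)\ge w_\kappa s_i(\kappa)\ \ \forall i,\kappa. \tag{5}$$

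To separate a point $(z,\eta)$, we will test only one contract per buyer: prices $4z$, with a level close to the median surplus. We use the following consequence of the ellipsoid method (Grötschel, Lovász and Schrijver, 1988, Theorem 6.4.1).

**Fact 1.** *Suppose that an oracle, given a point of $\mathbb Q^d$, either accepts it or returns a linear inequality that the point violates and that has encoding length at most $\ell$. In time $\mathrm{poly}(d,\ell)$, the ellipsoid method either finds an accepted point or collects inequalities with no common solution.*

Indeed, as long as no point is accepted, the answers are valid for the polyhedron defined by all the returned inequalities.

Given randomized contracts, draw contracts $\kappa_i=(y^i,w_i)\sim\gamma^i$ and types $t_i$ independently. We call the resulting tuple $(X_1,\dots,X_n)$ a *request profile*. The randomized contracts are *feasible* if $\sum_i\Pr[j\in X_i]\le3/4$ for every item $j$. Their *value* is

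$$W:=\sum_i\mathbb E\big[w_i\,\mathbf 1\{t_i\text{ accepts }\kappa_i\}\big].$$

**Theorem 1.** *A polynomial-time algorithm outputs randomized contracts that, with probability at least $9/10$, are feasible and have value $W\ge\Lambda^*/8-C$.*

*Proof.* Let $\delta:=1/(8nm)$. For each $\theta\in\{0,C/8,2C/8,\dots,mC/8\}$, we run the ellipsoid method in the variables $(z,\eta)$ with the following oracle.

*The oracle.* If $z\ge0$, $\eta\ge0$ or $\frac12z(M)+\sum_i\eta_i\le\theta$ fails, return a violated inequality among these. Otherwise set $y:=4z$, and do the following for each buyer with $c_i>0$.

1. Draw $K$ fresh types. Let $w_i$ be the largest multiple of $c_i$, possibly $0$, such that $u_i(t_i,y)\ge w_i$ for at least half of them.
2. If $w_i>0$, compute the empirical versions $\hat s$ and $\hat q_j$ of $s_i(y,w_i)$ and $q_{ij}(y,w_i)$ on these samples.
3. If $w_i>0$ and the point violates $\eta_i+\sum_jz_j\hat q_j\ge w_i\hat s$, return this inequality and store the contract together with its estimates.

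If no inequality is returned, accept.

After all the runs, we solve LP (4) restricted to the stored contracts, with their estimated coefficients, and output its solution.

*Running time and accuracy.* The returned inequalities have encoding length $\mathrm{poly}(I,\log K)$, regardless of the query point. By Fact 1, there are $\mathrm{poly}(I,\log K)$ calls in total. In each call, $y$ is fixed before the samples are drawn. By Hoeffding's inequality and a union bound, a polynomial $K$ ensures the following with probability at least $9/10$: in every call, and for every buyer, level and item, the empirical acceptance and request frequencies are within $\delta$ of the true probabilities. We assume this event.

*Accepted points.* Suppose that the oracle accepts $(z,\eta)$, and consider a buyer with $c_i>0$. Fewer than half of the samples have $u_i\ge w_i+c_i$, so $\Pr[u_i\le w_i+c_i]\ge1/2-\delta\ge1/4$. Lemma 4 gives

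$$\mathbb E\,u_i(t_i,y)\le2w_i+6c_i.$$

If $w_i>0$, Lemma 3 shows that every accepting sample has $z(X_i)=y(X_i)/4\le w_i/2$. Since the tested inequality holds and $\hat s\ge1/2$, we get $\eta_i\ge\hat s\,w_i/2\ge w_i/4$. The bound $\eta_i\ge w_i/4$ is trivial if $w_i=0$. Hence

$$\eta_i\ge\tfrac18\,\mathbb E\,u_i(t_i,y)-\tfrac34c_i .$$

This also holds when $c_i=0$, because then $u_i=0$. Summing over the buyers and using $z(M)/2=y(M)/8$ gives

$$\theta\ \ge\ \tfrac18\Lambda(y)-\tfrac34C\ \ge\ \tfrac18\Lambda^*-\tfrac34C. \tag{6}$$

*The output.* Replacing the estimates by true probabilities raises each supply row by at most $n\delta\le1/4$, so the output is feasible. It lowers the objective by at most $\sum_i\delta mc_i\le C/8$.

If the right side of (6) is not positive, the bound on $W$ is trivial. Otherwise, let $\theta$ be the largest grid point strictly below it. Since $\Lambda^*\le mC$, we have $\theta\ge\Lambda^*/8-7C/8$. By (6), the run for this $\theta$ accepts no point, so its inequalities have no common solution. The dual of the restricted LP therefore has value above $\theta$, and so does the restricted LP itself. We conclude that $W\ge\theta-C/8\ge\Lambda^*/8-C$. ∎

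## 5 Randomized Contracts: Resolving Conflicts Online

Feasible contracts respect supply only in expectation. Giving each requested item to a buyer with constant probability does not solve the problem, since a subadditive buyer may lose almost all their value in this way. Instead, we give each buyer a random vector of *scores* that has the same distribution as the competition they face.

Fix feasible randomized contracts. Consider the infinite rooted tree in which every node has $n$ children and holds an independent request profile. Every item *reaches* the root. Item $j$ reaches the $i$-th child of a node if it reaches that node and $j\in X_i$ in that node's profile. Let $h_j$ be the largest depth that item $j$ reaches, with the root at depth $0$. Let $H$ be the distribution of the vector $h=(h_j)_{j\in M}$.

**Lemma 5.** *A sample from $H$ can be generated by visiting at most $4m$ nodes in expectation. Moreover, let $(X_1,\dots,X_n)$ be a request profile, and let $h^1,\dots,h^n\sim H$ be independent of it and of each other. Then the vector $g$ defined by*

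$$g_j:=\max\big(\{0\}\cup\{1+h^k_j:\ j\in X_k\}\big) \tag{7}$$

*also has distribution $H$.*

*Proof.* The expected number of nodes at depth $d$ reached by item $j$ is $(\sum_i\Pr[j\in X_i])^d\le(3/4)^d$. Thus $h$ is finite almost surely, and at most $4m$ nodes are reached by some item in expectation. Only these nodes need to be generated.

For the second claim, let $(X_k)_k$ be the profile at the root. Let $h^k$ be the vector obtained by starting all the items at the $k$-th child. These vectors are independent samples from $H$, independent of the root's profile. Formula (7) then gives exactly the depths reached from the root. ∎

We now define an ideal allocation process. Draw the contracts, the types, a *threshold* $\tau\sim H$ and scores $h^1,\dots,h^n\sim H$, all independently. Buyer $i$ *claims* the set

$$Q_i:=\{j\in X_i:\ h^i_j\ge\tau_j\}$$

and receives $A_i:=Q_i\setminus\bigcup_{k<i}Q_k$.

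**Lemma 6.** *Condition on any contract $\kappa_i=(y^i,w_i)$ and any type $t_i$ that accepts it. Then $v_i(t_i,A_i)\ge w_i/6$ with probability at least $1/6$.*

*Proof.* Define $g$ by (7), using the actual pairs $(X_k,h^k)$ for $k\ne i$ and an independent copy of $(X_i,h^i)$. By Lemma 5, conditionally on $(\kappa_i,t_i)$, the vectors $h^i,\tau,g$ are independent samples from $H$.

If $\tau_j\ge g_j$, then every $k\ne i$ with $j\in X_k$ has $h^k_j<\tau_j$ and does not claim $j$. Therefore

$$A_i\supseteq\{j\in X_i:\ h^i_j\ge\tau_j\ge g_j\}.$$

Permuting the three vectors in this expression gives six identically distributed sets whose union is $X_i$. By Lemma 3, $v_i(t_i,X_i)\ge w_i$. By subadditivity, at least one of the six sets always has value at least $w_i/6$. Each of them therefore has this property with probability at least $1/6$. Monotonicity concludes the proof. ∎

## 6 How to Turn Randomized Contracts into Truthful Menus

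Real buyers need not follow the ideal process. We set prices so that the seller is indifferent about *which* bundle a buyer takes, and only cares that the buyer takes one.

The seller draws the contracts $\kappa_i=(y^i,w_i)$ and the threshold $\tau$ once, and sets the *fees* $f_i:=w_i/12$. Note that $\sum_if_i\le mC/12$. Given these draws, the pairs $(t_k,Q_k)$ are independent across buyers. For $S\subseteq M$, define

$$\Phi_i(S):=\mathbb E\Bigg[\sum_{k\ge i}f_k\,\mathbf 1\Big\{v_k\Big(t_k,\ (S\cap Q_k)\setminus\bigcup_{i\le l<k}Q_l\Big)\ge2f_k\Big\}\Bigg], \tag{8}$$

where the expectation is over types and scores. This is the expected sum of the fees of the well-served buyers when the ideal process starts from buyer $i$ with items $S$. We have $\Phi_{n+1}=0$, and independence gives

$$\Phi_i(S)=\mathbb E\Big[f_i\,\mathbf 1\{v_i(t_i,S\cap Q_i)\ge2f_i\}+\Phi_{i+1}(S\setminus Q_i)\Big]. \tag{9}$$

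Before the sale, the seller draws $K'$ independent scenarios $(t_k,h^k)_{k}$. Let $\hat\Phi_i(S)$ be the average over these scenarios of the expression inside (8). It is monotone in $S$ and can be evaluated with $nK'$ value queries. The seller posts the prices

$$P_i(T\mid S):=f_i+\hat\Phi_{i+1}(S)-\hat\Phi_{i+1}(S\setminus T), \tag{10}$$

which are nonnegative. To keep the running time polynomial in the worst case, the seller sells nothing if generating the $1+nK'$ samples from $H$ requires more than $96m^2(1+nK')$ nodes.

The *suggested bundle* of buyer $i$ is $S\cap Q_i$, computed from their real type and a fresh score. Given the score, finding it takes one demand query and one value query.

**Theorem 2.** *For a polynomial $K'$ and feasible randomized contracts of value $W$, the sequential menu (10) has expected revenue at least $(W-C)/72$. This holds whenever each buyer purchases some bundle if their suggested bundle gives them positive utility.*

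*Proof.* Let $\delta':=C/(144(2n+1))$. Let $G$ be the event that the node limit is not exceeded and that $|\hat\Phi_i(S)-\Phi_i(S)|\le\delta'$ for all $i$ and $S$.

By Lemma 5 and Markov's inequality, the node limit is exceeded with probability at most $1/(24m)$. Each scenario contributes a number in $[0,mC/12]$, and there are $n2^m$ pairs $(i,S)$. By Hoeffding's inequality, a polynomial $K'$ makes the probability of an inaccurate estimate at most $1/(24m)$. Hence $\Pr[G]\ge1-1/(12m)$.

Fix the seller's draws in $G$, a buyer $i$, and the set $S$ of items available to them. The type and the fresh score of buyer $i$ are independent of $S$. Let $S'$ be the set of items left after their turn. Whatever the buyer does, (10) gives

$$\text{payment of }i+\hat\Phi_{i+1}(S')=\hat\Phi_{i+1}(S)+f_i\,\mathbf 1\{i\text{ purchases}\}. \tag{11}$$

Let $T:=S\cap Q_i$ be the suggested bundle, and define

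$$L:=\hat\Phi_{i+1}(S)-\hat\Phi_{i+1}(S\setminus T)\ge0,\qquad Z:=f_i\,\mathbf 1\{v_i(t_i,T)\ge2f_i\}-L.$$

Always $Z\le f_i$. If $Z>0$, then $v_i(t_i,T)\ge2f_i>0$ and $L<f_i$. In that case $T$ is nonempty and costs $f_i+L<v_i(t_i,T)$, so the buyer purchases something. Thus $Z\le f_i\mathbf 1\{i\text{ purchases}\}$.

Using (9), the accuracy of the estimates, and then (11), we obtain

$$\hat\Phi_i(S)\ \le\ \hat\Phi_{i+1}(S)+\mathbb E Z+2\delta'\ \le\ \mathbb E\big[\text{payment of }i+\hat\Phi_{i+1}(S')\big]+2\delta'.$$

We take expectations over $S$ and sum over the buyers. The sum telescopes, so the expected revenue for the fixed draws is at least

$$\hat\Phi_1(M)-2n\delta'\ \ge\ \Phi_1(M)-(2n+1)\delta'\ =\ \Phi_1(M)-\frac C{144}.$$

It remains to average over the seller's draws. Since $2f_i=w_i/6$, Lemma 6 gives

$$\mathbb E\,\Phi_1(M)\ \ge\ \sum_i\frac16\,\mathbb E\Big[\frac{w_i}{12}\,\mathbf 1\{t_i\text{ accepts }\kappa_i\}\Big]=\frac W{72}.$$

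Outside $G$, the revenue is nonnegative and $\Phi_1(M)\le mC/12$. Discarding this event loses at most another $C/144$. The expected revenue is therefore at least $W/72-C/72$. ∎

A utility-maximizing buyer satisfies the condition of Theorem 2. We can now prove the main result.

**Theorem 3.** *For buyers with valuations that are subadditive over independent items, a randomized algorithm with value and demand queries runs in time $\mathrm{poly}(I)$ and outputs a sequential menu with expected revenue at least $\mathrm{OPT}/1548$. Each price can be evaluated in polynomial time. For every outcome of the algorithm's coins, the mechanism is DSIC and ex-post individually rational.*

*Proof.* Let $\mathrm{Rev}_1\ge R/4$ be the expected revenue of the menu of Lemma 1. Let $\mathrm{Rev}_2$ be the expected revenue of menu (10), built on the output of Theorem 1. If $C=0$, we replace the second menu by one that sells nothing.

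Revenue is always nonnegative, so Theorems 1 and 2 give

$$\mathrm{Rev}_2\ \ge\ \frac9{10}\cdot\frac{\Lambda^*/8-2C}{72}=\frac{\Lambda^*-16C}{640}.$$

This inequality also holds when $C=0$, because then $\Lambda^*=0$. By Lemma 2 and (2),

$$\mathrm{OPT}\le3R+2B+32C+1280\,\mathrm{Rev}_2\le67R+1280\,\mathrm{Rev}_2\le268\,\mathrm{Rev}_1+1280\,\mathrm{Rev}_2 .$$

The algorithm outputs the first menu with probability $268/1548$ and the second one otherwise. ∎

Fixing the best outcome of the coins gives the following consequence.

**Corollary 1.** *Every instance has a deterministic, DSIC and ex-post individually rational mechanism with revenue at least $\mathrm{OPT}/1548$.*

## A Proofs Omitted From Section 3

**Proof of Lemma 1.** Discard the pairs with $r_{ij}=0$. For each remaining pair, let $x_{ij}$ attain $r_{ij}$, and let $\xi_{ij}:=\min\{\zeta_{ij},\Pr[V_{ij}\ge x_{ij}]\}$. Mark the pair independently with probability $\xi_{ij}/\Pr[V_{ij}\ge x_{ij}]$. Buyer $i$ may purchase one unsold item $j$ with $(i,j)$ marked, at price $x_{ij}$. All other bundles have infinite price.

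Call $(i,j)$ *active* if it is marked and $V_{ij}\ge x_{ij}$. These events are independent and have probabilities $\xi_{ij}\le\zeta_{ij}$. Only active pairs trade. If $(i,j)$ is active and no other active pair involves $i$ or $j$, then buyer $i$ purchases item $j$.

By the constraints of LP (1), no other pair involving $i$ is active with probability at least $1/2$. The same holds, independently, for $j$. The revenue is thus at least $\sum_{i,j}x_{ij}\xi_{ij}/4=R/4$. ∎

**Proof of Lemma 2.** We use the following form of the theorem of Myerson (1981). If a buyer with random value $V\ge0$ for one item chooses a best option from a finite list of pairs (probability, payment) that contains $(0,0)$, then the expected payment is at most $\sup_{x\ge0}x\Pr[V\ge x]$.

Fix a BIC and interim individually rational mechanism and a buyer $i$. We drop the index $i$, except in $M_i$ and in $R_i:=\sum_jr_{ij}$. If a type has large items, its *top* item is the large item with the greatest $V_j$, with ties broken by index.

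*Types with a top item.* Fix $j$ and $t_{-j}$. Let $\Theta$ be the set of values $s$ of $t_j$ for which $j$ is the top item of $(s,t_{-j})$. For $s\in\Theta$, let $V(s)$ be the value of item $j$ and $p(s)$ the payment. Let $\pi(s)$ be the probability of receiving $j$, and let $Y(s)$ be the expected value of the received bundle with $j$ removed.

By subadditivity, the truthful utility of $s$ is at most $V(s)\pi(s)+Y(s)-p(s)$. By monotonicity, reporting $s'$ yields at least $V(s)\pi(s')-p(s')$. Hence

$$V(s)\pi(s)+Y(s)-p(s)\ \ge\ V(s)\pi(s')-p(s') \tag{12}$$

for every $s'\in\Theta$. By individual rationality, (12) also holds for a null option with $\pi=p=0$.

We now apply the standard price-discount argument (see Balcan et al., 2005). Consider the single-item list with the options $(\pi(s'),p(s')/2)$ for $s'\in\Theta$ and the null option. Let $s^*$ be the option chosen by value $V(s)$, so that

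$$V(s)\pi(s^*)-p(s^*)/2\ \ge\ V(s)\pi(s)-p(s)/2 .$$

Adding (12) with $s'=s^*$ gives $p(s)\le2\cdot p(s^*)/2+2Y(s)$.

Item $j$ is large for every $s\in\Theta$. Myerson's theorem, applied conditionally on $t_j\in\Theta$, and (3) show that $\sum_{s\in\Theta}\Pr[t_j=s]\,p(s^*)/2\le r_j$. Therefore

$$\sum_{s\in\Theta}\Pr[t_j=s]\,p(s)\ \le\ 2r_j+2\sum_{s\in\Theta}\Pr[t_j=s]\,Y(s).$$

*Summing over types.* Let $N(t)$ be the sum of $V_k$ over the large items of $t$ other than the top one. By monotonicity and subadditivity, the quantity $Y$ of type $t$ is at most $\mathbb E\,v(t,\sigma(t)\cap M_i(t))+N(t)$. A type with no large item pays at most $\mathbb E\,v(t,\sigma(t)\cap M_i(t))$, by individual rationality. Averaging over $t_{-j}$ and summing over $j$ gives

$$\mathbb E\,p\ \le\ 2R_i+2\,\mathbb E\,v(t,\sigma(t)\cap M_i(t))+2\,\mathbb E N.$$

A large item $j$ contributes to $N$ only if some other large item $k$ has $V_k\ge V_j$. Independence, (3) and the constraints of LP (1) give

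$$\mathbb EN\le\sum_j\mathbb E\Big[\mathbf 1\{j\text{ large}\}\sum_{k\ne j}V_j\Pr[V_k\ge V_j,\ k\text{ large}\mid t_j]\Big]\le\sum_j\zeta_jR_i\le\frac{R_i}2 .$$

*Summing over buyers.* We have shown that the revenue is at most

$$3R+2\sum_i\mathbb E\,v_i\big(t_i,\sigma_i(t_i)\cap M_i(t_i)\big).$$

For any $y\ge0$, the definition of $u_i$ gives

$$v_i\big(t_i,\sigma_i\cap M_i(t_i)\big)\le u_i(t_i,y)+\beta(\sigma_i)+y(\sigma_i).$$

Each item is allocated at most once, so $\sum_i\mathbb E[\beta(\sigma_i)+y(\sigma_i)]\le B+y(M)$. The revenue is thus at most $3R+2B+2\Lambda(y)$. Taking the infimum over $y$ concludes the proof. ∎

## B Proofs Omitted From Section 4

**Proof of Lemma 3.** For every $T\subseteq D$, subadditivity and the optimality of $D$ give

$$v_i(t_i,T)\ \ge\ v_i(t_i,D)-v_i(t_i,D\setminus T)\ \ge\ \beta(T)+y(T). \tag{13}$$

Every $j\in D$ is small, so (13) with $T=\{j\}$ gives $y_j\le V_{ij}-\beta_j\le c_i$.

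If $y(D)<w$, then $X_i=D$ and $v_i(t_i,D)\ge u_i(t_i,y)\ge w$. Otherwise, the choice of the shortest prefix gives $w\le y(X_i)\le w+c_i\le2w$, and (13) gives $v_i(t_i,X_i)\ge y(X_i)\ge w$. ∎

**Proof of Lemma 4.** We use the two-point case of Theorem 3.1.1 of Talagrand (1995). Let $A$ be a subset of a finite product probability space, and define

$$d(t):=\min_{t^1,t^2\in A}\big|\{j:\ t_j\ne t^1_j\text{ and }t_j\ne t^2_j\}\big| .$$

Then $\mathbb E\,2^{d(t)}\le\Pr[A]^{-2}$.

Take $A:=\{t:u_i(t,y)\le a\}$. Since $\Pr[A]\ge1/4$, Jensen's inequality gives $\mathbb E\,d(t)\le4$.

Fix a type $t$, points $t^1,t^2$ attaining $d(t)$, and a bundle $T$ attaining $u_i(t,y)$. Partition $T$ into $T_1,T_2,T_3$ so that $t$ agrees with $t^1$ on $T_1$, agrees with $t^2$ on $T_2$, and $|T_3|\le d(t)$. For $k=1,2$, Assumption 1 implies that $T_k$ consists of small items of $t^k$ and has the same value under $t$ and $t^k$. By subadditivity,

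$$u_i(t,y)\ \le\ u_i(t^1,y)+u_i(t^2,y)+\sum_{j\in T_3}(V_{ij}-\beta_j)\ \le\ 2a+c_i\,d(t).$$

Taking expectations concludes the proof. ∎
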